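\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Fa}{\mathcal{F}}
\newcommand{\Ga}{\mathcal{G}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Ka}{\mathcal{K}}
\newcommand{\Ma}{\mathcal{M}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\Ra}{\mathcal{R}}
\newcommand{\Vf}{\mathsf{V}}
\newcommand{\Lf}{\mathsf{L}}
\DeclareMathOperator{\Sig}{Sig}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
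\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cone}{cone}

\begin{document}

\title[Riemann-Roch for $L$-Classes of Self-Dual Sheaves]
{A Riemann-Roch Theorem for the $L$-Classes of Self-Dual Sheaves on Algebraic Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the Cappell-Shaneson $L$-class of every self-dual constructible
complex on a compact complex algebraic variety is an algebraic cycle. More
precisely, the $L$-class transformation factors naturally through the
Grothendieck group of coherent sheaves, and thus through the Chow groups. No
Hodge structure on the complex is assumed. The main step is a formula, in terms
of Higgs bundles, for the $L$-class of an indefinite Hermitian local system with
nonresonant singularities along a normal crossing divisor. As an application, we
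obtain a Gysin formula for twisted $L$-classes modulo rational equivalence.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We prove a Riemann-Roch theorem that expresses the topological $L$-class of an
arbitrary self-dual constructible complex on a compact complex algebraic variety
in terms of coherent sheaves.

Goresky and MacPherson \cite{gm} defined the $L$-class of a singular space from
the intersection homology signatures of its subspaces with trivial normal bundle.
Cappell and Shaneson \cite{cs} extended the construction to self-dual complexes
of sheaves. For compact varieties $X$ it yields a natural transformation
\[ L_*: W(X) \longrightarrow H_{2*}(X;\Q) \]
on the Witt group of such complexes. It is one of three classical transformations
of this kind, the others being MacPherson's Chern class \cite{mac} and the Todd
class $\tau_*$ of Baum, Fulton and MacPherson \cite{bfm}. Those two take values in
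Chow groups. The subspaces used to define $L_*$ are not complex, and the
definition gives no reason for its values to be algebraic.

Brasselet, Sch\"urmann and Yokura \cite{bsy} identified $L_*$ with their motivic
Hirzebruch class at $y=1$ on direct images of constant sheaves of smooth
varieties. They also stated the conjecture $L_*(X)=IT_{1*}(X)$ for the
intersection complex. Banagl \cite{banagl} showed that these two classes obey the
same Gysin formula. The conjecture was proved for rational homology manifolds by
Fern\'andez de Bobadilla, Pallar\'es and Saito \cite{fp,fps}, who also
constructed a natural map from Hodge modules to the Witt group. Aligholi, Maxim
and Sch\"urmann \cite{ams} treated, among others, toric varieties, Schubert
varieties, surfaces and threefolds.

Hodge modules, however, reach only a small part of $W(X)$. On a curve of genus at
least two, each Fuchsian representation in $SU(1,1)$ defines a basis element of
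$W(X)$, and only finitely many of them underlie a variation of Hodge structure. To
understand $L_*$ itself, one must allow arbitrary monodromy. Twisting by local
systems is also one of the obstacles to calculation named in \cite{banagl}. For a
local system on a closed manifold the answer is the formula of Atiyah
\cite{atiyah69} and Meyer \cite{meyer}. It was carried over to singular spaces in
\cite{bcs}, for local systems that extend across the singularities. For local
systems that do not extend, there are formulae on curves \cite{atiyah87}, and the
$G$-signature theorem covers finite monodromy.

Let $D=\bigcup D_i$ be a simple normal crossing divisor, possibly empty, in a
connected smooth projective variety $X$. Let $V$ be a simple complex local system
on $X-D$ with a nondegenerate flat Hermitian form $h$, of any signature. We call
$(V,h)$ \emph{nonresonant} if the monodromy around each $D_i$ has no positive real
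eigenvalue. Nonabelian Hodge theory attaches to $(V,h)$ a Higgs bundle
$E_+\oplus E_-$, and the bounded holomorphic sections of the two summands form
algebraic vector bundles $\bar E_\pm$ on $X$. Write $\ch_{(2)}=\sum 2^k\ch_k$.
Our first result is Theorem \ref{thm.higgs}:

\begin{thm*}
If $(V,h)$ is nonresonant, then
\[ L_*(IC_X(V,h)) = \ch_{(2)}(\bar E_+-\bar E_-)\, L^*(X)
   \prod_i \big(1+\tanh [D_i]\big) \cap [X]. \]
\end{thm*}

A small unitary twist makes any local system nonresonant, and we determine how the
$L$-class jumps under such a twist. This gives a recursive procedure for
computing $L_*$, and it proves Theorem \ref{thm.alg}:

\begin{thm*}
The $L$-class of every self-dual algebraically constructible complex on a compact
complex algebraic variety is a rational linear combination of classes of
algebraic subvarieties.
\end{thm*}

For instance, if a closed oriented smooth manifold $Y$ of even dimension maps to
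$X$, and the map is stratified over an algebraic stratification of $X$, then the
image of $L_*(Y)$ is algebraic (Corollary \ref{cor.maps}). Here $Y$ need not carry
a complex structure.

The cycle can be chosen canonically and functorially up to rational equivalence.
Let $G_0(X)$ be the Grothendieck group of coherent sheaves. Put
$\td_{(2)}=\sum 2^{-k}\tau_k$, where $\tau_k$ is the component of $\tau_*$ of
complex dimension $k$. Our main result, Theorem \ref{thm.rr}, asserts:

\begin{thm*}
On compact complex algebraic varieties there is a natural transformation
$\Sig: W(X)\to G_0(X)$ such that
\[ L_* = \td_{(2)}\circ \Sig . \]
It sends a nonresonant local system to
$([\bar E_+]-[\bar E_-])\sum_p[\Omega^p_X(\log D)]$. In particular, the
Cappell-Shaneson transformation lifts to a natural transformation with values in
the rational Chow groups.
\end{thm*}

For the intersection complex of a projective variety, $\Sig$ is the motivic Chern
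class at $y=1$. The equality $L_*(X)=IT_{1*}(X)$ is thus the special case of
constant coefficients (Example \ref{ex.hodge}).

Several ideas are borrowed. Deforming a Hermitian form and reading off its jumps
from a Jantzen filtration is a method from the study of unitary representations
\cite{altv}. Davis and Vilonen \cite{dv} used it to compare signatures with Hodge
filtrations, and theirs is the closest precedent for our induction. The splitting
$E_+\oplus E_-$ is the usual Higgs description of $U(p,q)$-local systems
\cite{simpson92}. We use the theory of tame harmonic bundles and twistor modules
of Simpson, Sabbah and Mochizuki \cite{simpson90,sabbah,moc07,moc15}, and state
what we need from it. The degree zero part of the main theorem is a direct
consequence of their Hodge-Riemann relations. The higher degrees require pairings
with cohomology classes that are not algebraic. We compute these as indices of an
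operator on $X-D$, which nonresonance forces to have compact resolvent.

Sections \ref{sec.lclass} -- \ref{sec.higgs} prove the first two theorems and do
not use twistor modules. Sections \ref{sec.sig} and \ref{sec.rr} construct $\Sig$,
compare it with $L_*$, and establish its Gysin formula.

\section{The $L$-Class of a Self-Dual Complex}
\label{sec.lclass}

Varieties are complex and compact, and may be reducible. Complexes of sheaves have
complex coefficients and are bounded and algebraically constructible, unless we
say otherwise. Let $\Fa^\vee$ be the complex conjugate of the Verdier dual of
$\Fa$. A \emph{self-dual complex} is a complex with a Hermitian isomorphism
$\Fa\to\Fa^\vee$. Complexifications of real symmetric complexes are examples, and
so are those of skew-symmetric ones after multiplying the form by $i$. The Witt
group $W(X)$ of self-dual complexes \cite{balmer} is covariant for morphisms of
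varieties.

By \cite{youssin,sw}, a self-dual complex has the same class as its zeroth perverse
cohomology, and $W(X)$ is the direct sum of the Witt groups of the self-dual
simple perverse sheaves. A simple perverse sheaf has endomorphism ring $\C$, so
each summand is $\Z$. Hence $W(X)$ is free on classes $[IC_Z(V,h)]$. Here
$Z\subset X$ is closed and irreducible, $V$ is a simple local system on a dense
smooth open subset of $Z$, and one flat Hermitian form $h\neq0$ is chosen for each
$V$ that admits one. We say that a class has \emph{dimension} less than $n$ if it
involves only $Z$ with $\dim Z<n$. If $\pi:Z'\to Z$ is birational, then
\begin{equation}\label{equ.birat}
 \pi_*[IC_{Z'}(V,h)]-[IC_Z(V,h)] \ \text{ has dimension less than } \dim Z .
\end{equation}

We recall the definition of $L_*$. Let $\xi\in H^{2k}(X;\Q)$, and let $u$ denote
the orientation class of a sphere. After replacing $\xi$ by a multiple, there is a
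smooth map $g:X\times S^{2N}\to S^{2k+2N}$, with $N$ large, such that
$g^*u=\xi\times u$. Fix a Whitney stratification adapted to $\Fa$. The fiber $F$
of $g$ over a point that is a regular value on every stratum will be called a
\emph{slice} dual to $\xi$. The pullback of $\Fa[-k]$ to $F$ is self-dual, and
\begin{equation}\label{equ.defl}
 \langle \xi, L_{2k}(\Fa)\rangle = \sign R\Gamma(F;\Fa)[-k].
\end{equation}
This defines a natural transformation on $W$, by \cite{cs} and \cite{bsy} applied
to the real and imaginary parts of the form.

The Hermitian forms on $IC_Z(V,h)$ and on a slice each involve a power of $i$,
which is determined up to sign. We fix the signs by the Atiyah-Meyer formula
\begin{equation}\label{equ.am}
 L_*(IC_X(V,h))=\ch_{(2)}(V_+-V_-)\,L^*(X)\cap[X]
\end{equation}
for local systems defined on all of a smooth $X$, where $V_\pm$ are maximal
positive and negative subbundles. Degree zero fixes the first sign, and the top
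degree fixes the second. The remaining degrees then hold by multiplicativity. To
test signs we can use powers of a curve of genus two with its uniformizing
$SU(1,1)$-local system. These have nonzero signature in every dimension.

\begin{lemma}\label{lem.proj}
Let $A$ be a covariant functor from varieties to abelian groups. A natural
transformation $W\to A$ defined on projective varieties extends uniquely to all
compact varieties.
\end{lemma}
\begin{proof}
Let $W'(X)$ be the colimit of $W(X')$ over all morphisms $X'\to X$ with $X'$
projective. We show that $W'(X)\to W(X)$ is bijective. For each irreducible closed
$Z\subset X$, choose a birational morphism $\tilde Z\to Z$ with $\tilde Z$
projective. By (\ref{equ.birat}), the classes $[IC_{\tilde Z}(V,h)]$ map to a basis
of $W(X)$. It suffices to see that they generate $W'(X)$.

Consider a basis element of $W(X')$ with support $Z'$ of dimension $n$, and argue
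by induction on $n$. Let $Z$ be the image of $Z'$. Choose a projective $Z''$,
birational over $Z'$, that maps to $\tilde Z$ over $X$. Modulo classes of dimension
less than $n$, our element lifts to $Z''$. The image of the lift in $W(\tilde Z)$
is a combination of the chosen classes and of classes of dimension less than
$\dim Z\le n$.
\end{proof}

\section{Behavior of the $L$-Class Under Kummer Twists}
\label{sec.kummer}

Let $P$ be smooth and projective, and let $t$ be the coordinate on $\pr^1$. Let $j$
be the inclusion of $P\times\C^*$ in $P\times\pr^1$. For real $s$, the connection
$\Oo\,t^s$ defines a rank one local system $\Ka_s$ with a positive definite form.
Let $\Fa$ be a simple self-dual perverse sheaf on $P\times\pr^1$ with
$j^*\Fa\neq0$, and put
\[ \Fa^s=j_{!*}(j^*\Fa\otimes\Ka_s). \]

We use Beilinson's construction \cite{beilinson}. Let $R=\C\{s\}$, with the
conjugation that fixes $s$, and let $K$ be its fraction field. The $\Ka_s$ form a
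local system $\Ka$ of free $R$-modules. Set $\Aa=j_!(j^*\Fa\otimes\Ka)$. Its dual
over $R$ is $\Aa^\vee=Rj_*(j^*\Fa\otimes\Ka)$, and the natural map
$\phi:\Aa\to\Aa^\vee$ is Hermitian. Both objects are perverse and torsion free,
because $j$ is affine. The monodromy on the nearby cycles of $\Fa$ has finitely many
eigenvalues. Hence $\phi$ is invertible over $K$, and also at small $s\ne0$, where
$\Aa$ specializes to $\Fa^s$. The cones
\[ \Psi=\cone(\phi)=\Aa^\vee/\Aa, \qquad \Xi=\cone(s\phi)=s^{-1}\Aa^\vee/\Aa \]
are perverse sheaves over $\C$. They are self-dual for the forms $\Res_{s=0}\phi$
and $\Res_{s=0}s\phi$, respectively, and $s$ acts on them as a self-adjoint
nilpotent operator. The sheaf $\Psi=\Psi_0\oplus\Psi_\infty$ is the sum of the
unipotent nearby cycles at $t=0$ and $t=\infty$.

A self-dual perverse sheaf $\Ga$ with a self-adjoint nilpotent operator $s$ has
primitive parts
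\[ \Pi_\ell(\Ga)=\ker s^{\ell+1}/(\ker s^\ell+s\ker s^{\ell+2}), \]
with nondegenerate forms $(s^\ell x,y)$. The negative part of the monodromy
filtration is isotropic, and reduction by it gives
\begin{equation}\label{equ.prim}
 [\Ga]=\sum_{\ell\text{ even}}[\Pi_\ell(\Ga)].
\end{equation}
Define the \emph{jump} of $\Fa$ to be $J(\Fa)=\sum_{\ell\ge0}[\Pi_\ell(\Psi)]$. Its
dimension is less than that of the support of $\Fa$.

\begin{defn}
A natural transformation $\delta:W\to A$ \emph{satisfies the jump formula} if, for
all $P$ and $\Fa$ as above and all sufficiently small $s>0$,
\[ \delta(\Fa^s)=\delta(\Fa)+\delta(J(\Fa)). \]
\end{defn}

\begin{prop}\label{prop.jump}
The transformation $L_*$ satisfies the jump formula.
\end{prop}
\begin{proof}
Let $F$ be a slice for a stratification adapted to all the complexes above. The
functor $R\Gamma(F;-)[-k]$ commutes with duality, cones and change of coefficients.
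It takes $\phi$ to a Hermitian map $\phi_F$ of perfect complexes over $R$, which is
invertible over $K$. For small real $s\ne0$, the signature of the specialization of
$\phi_F$ depends only on the sign of $s$. Call it $\sigma_\pm$. We claim that
\[ \sigma_+-\sigma_-=2\sign\cone(\phi_F). \]
Both sides are homomorphisms on the Hermitian Witt group of $K$. For the right
side, this holds because the cone is the connecting homomorphism of the
localization sequence \cite{balmer}. That Witt group is generated by
$\langle1\rangle$ and $\langle s\rangle$, for which the claim is clear.

Applied to $s\phi_F$, the claim gives $\sigma_++\sigma_-=2\sign\cone(s\phi_F)$. We
add the two equations. Since finitely many slices determine the $L$-class,
\[ L_*(\Fa^s)=L_*(\Xi)+L_*(\Psi) \]
for small $s>0$. Multiplication by $s$ maps $\Xi$ onto $\Psi$ and induces
isometries $\Pi_{\ell+1}(\Xi)\cong\Pi_\ell(\Psi)$. It also identifies $\Pi_0(\Xi)$
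with the image of $\Aa/s\Aa\to\Aa^\vee/s\Aa^\vee$, which is $\Fa$ with its given
form. So $[\Xi]+[\Psi]=[\Fa]+J(\Fa)$ by (\ref{equ.prim}).
\end{proof}

\begin{prop}\label{prop.reduce}
Let $\delta:W\to A$ be a natural transformation that satisfies the jump formula
and vanishes on nonresonant local systems. Then $\delta=0$.
\end{prop}
\begin{proof}
By Lemma \ref{lem.proj} we may work with projective varieties. A local system on a
point is nonresonant, so $\delta$ vanishes in dimension zero. Assume that it
vanishes in dimensions less than $n$, and consider $IC_Z(V,h)$ with $\dim Z=n$. By
resolution of singularities and (\ref{equ.birat}), we may assume that $Z$ is smooth
and that $V$ is defined off a simple normal crossing divisor $D$.

Choose general very ample divisors $A_0,A_\infty$ with $D+A_0\sim A_\infty$, and a
rational function $f$ with divisor $D+A_0-A_\infty$. Then
$D'=D\cup A_0\cup A_\infty$ has simple normal crossings. Tensoring with $f^*\Ka_s$
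multiplies the monodromy around each component of $D'$ by $e^{\pm2\pi is}$. Hence
$V\otimes f^*\Ka_s$ is nonresonant on $(Z,D')$ for small $s>0$.

Let $\Gamma\subset Z\times\pr^1$ be the closure of the graph of $f$. Let
$\Fa=IC_\Gamma(V,h)$, and let $p$ be the projection to $Z$. By (\ref{equ.birat}),
the jump formula and the induction hypothesis,
\[ \delta(IC_Z(V,h))=p_*\delta(\Fa)=p_*\delta(\Fa^s)
   =\delta(IC_Z(V\otimes f^*\Ka_s,h))=0. \qedhere \]
\end{proof}

\section{The Signature Operator on Manifolds with Cusps}
\label{sec.cusps}

\subsection{Cusp Metrics}
Slices are real manifolds, so we begin in the smooth category. Let $M$ be a closed
oriented manifold of even dimension. A \emph{divisor} $D=\bigcup D_i$ in $M$ is a
finite family of closed submanifolds of codimension two, with local complex
defining functions $z_i$ given up to nowhere vanishing smooth factors. We require
that the $z_i$ vanishing at a point be part of a coordinate system $(z,w)$ there,
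with $w$ real. Divisors pull back to products, and to submanifolds transverse to
all intersections of the $D_i$.

Put $M^\circ=M-D$ and $\rho_i=-\log|z_i|$. Estimates are understood on a finite
cover of $M$ by small coordinate polydiscs. On each of them we have the model
metric
\[ \sum_i\frac{|dz_i|^2}{|z_i|^2\rho_i^2}+|dw|^2 . \]
Smooth functions on $M$, the functions $1/\rho_i$ and the forms $dz_i/(z_i\rho_i)$
have bounded covariant derivatives of all orders for this metric. It follows that
any two models are uniformly equivalent, and that each has bounded derivatives with
respect to the other. A \emph{cusp metric} is a metric on $M^\circ$ that is
uniformly equivalent to the models and has bounded derivatives of all orders.

Cusp metrics are complete and have bounded curvature. They can be patched by
partitions of unity on $M$, and they restrict to cusp metrics on transverse
submanifolds. Fix a function $\rho\ge1$ on $M^\circ$ that is locally comparable to
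$1+\sum\rho_i$.

\begin{defn}
A Hermitian vector bundle $E$ on $M^\circ$ with a unitary connection is
\emph{confining} if its curvature is bounded and its compactly supported sections
satisfy, in $L^2$ norms,
\begin{equation}\label{equ.hardy}
 \|\rho v\|\le C(\|\nabla v\|+\|v\|).
\end{equation}
\end{defn}

Let $E$ be confining, and let $\eta$ be a smooth vector bundle on $M$. Using local
frames with bounded derivatives, we see that (\ref{equ.hardy}) also holds for forms
with values in $E\otimes\eta$. Since $\rho$ is proper, the Sobolev space $H^1$ of
such forms embeds compactly in $L^2$. Let $\eth$ be the signature operator twisted
by $E\otimes\eta$, graded by the chirality involution $\omega$. It is essentially
self-adjoint by completeness, and its domain is $H^1$ by the Bochner formula. So it
has compact resolvent. We denote its graded index by $\ind(M;E\otimes\eta)$.

The index is unchanged by bounded perturbations. It does not depend on the cusp
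metric either, since a linear path of metrics gives a norm continuous path of
Fredholm operators $H^1\to L^2$. It therefore depends additively on
$\eta\in K^0(M)$.

\subsection{Flat Hermitian Bundles}
Let $(V,h)$ be a flat bundle on $M^\circ$ with a nondegenerate Hermitian form.
Assume that no monodromy around a $D_i$ has a positive real eigenvalue. Then
$j_!V=Rj_*V$ for the inclusion $j$ of $M^\circ$. Let $\sigma(M;V)$ be the signature
of the middle cohomology of $j_!V$.

A positive definite metric $\gamma$ on $V$ splits the flat connection as
$\nabla+\Phi$, with $\nabla$ unitary and $\Phi$ a one-form of self-adjoint
endomorphisms. Write $h=\gamma(\epsilon\,\cdot,\cdot)$. The flatness of $h$ means
that $(\nabla-\Phi)\epsilon=\epsilon(\nabla+\Phi)$. If $\epsilon^2=1$, then
$\epsilon$ is unitary, so it is $\nabla$-parallel and anticommutes with $\Phi$. In
this case we let $E_\pm$ be its eigenbundles, with the connection $\nabla$.

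\begin{defn}
The metric $\gamma$ is \emph{admissible} if $\epsilon^2=1$, the curvature of
$\nabla$ is bounded, and locally
\[ \Phi=\sum_i\Big(A_i\frac{dz_i}{z_i}+A_i^*\frac{d\bar z_i}{\bar z_i}\Big)
        +\sum_a B_a\,dw_a \]
with $A_i,B_a,\nabla A_i,\nabla B_a$ bounded.
\end{defn}

Admissibility is independent of coordinates. It is inherited by products with
closed manifolds and by transverse submanifolds. It implies
$|\Phi|+|\nabla\Phi|\le C\rho$.

\begin{lemma}\label{lem.hardy}
If $\gamma$ is admissible, then $E_+$ and $E_-$ are confining.
\end{lemma}
\begin{proof}
Consider a circle on which only $\vartheta=\arg z_i$ varies. Its length is
comparable to $1/\rho_i$. Along it, $\Phi(\partial_\vartheta)$ is bounded and
self-adjoint, and it is $\nabla$-parallel up to $O(1/\rho_i)$. Let $\Phi_0$ be its
value at a base point. Let $U$ be the holonomy of $\nabla$ and $T$ the flat
monodromy. Then
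\[ [U,\Phi_0]=O(1/\rho_i),\qquad T=Ue^{-2\pi\Phi_0}+O(1/\rho_i), \]
uniformly in the other coordinates.

Suppose that an eigenvalue of $U$ tends to $1$ along a sequence of circles with
$\rho_i\to\infty$. In orthonormal frames, a subsequence of the pairs $(U,\Phi_0)$
converges to a commuting pair. The limit of $T$ then has a positive real
eigenvalue. This is impossible, because the characteristic polynomial of $T$ is
constant.

Thus for large $\rho_i$ the spectrum of $U$ stays away from $1$, and
$\int|\nabla_\vartheta v|^2d\vartheta\ge c\int|v|^2d\vartheta$. The vector
$\rho_i\partial_\vartheta$ has unit length in the model metric, which is rotation
invariant. Integrating over the other coordinates and summing over $i$ gives
(\ref{equ.hardy}).
\end{proof}

\begin{prop}\label{prop.signindex}
If $\gamma$ is admissible, then $\sigma(M;V)=\ind(M;E_+)-\ind(M;E_-)$.
\end{prop}
\begin{proof}
Let $d$ be the flat differential. In an orthonormal frame $(e_a)$ we have
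$d+d^*=\eth+\hat\Phi$, where
\[ \eth=\sum_a(e^a\wedge{}-\iota_{e_a})\nabla_{e_a},\qquad
   \hat\Phi=\sum_a(e^a\wedge{}+\iota_{e_a})\,\Phi(e_a). \]
Both operators are odd for the involution $\omega\otimes\epsilon$. The two Clifford
actions anticommute, so $\eth\hat\Phi+\hat\Phi\eth$ has order zero and is bounded by
$C|\nabla\Phi|\le C\rho$. The Bochner formula and (\ref{equ.hardy}) give, for
$0\le r\le1$,
\[ \|(\eth+r\hat\Phi)v\|^2\ge\|\nabla v\|^2-C\|\rho^{1/2}v\|^2
   \ge\tfrac12\|\nabla v\|^2-C\|v\|^2 . \]
Also $\hat\Phi:H^1\to L^2$ is bounded, again by (\ref{equ.hardy}). The operators
$\eth+r\hat\Phi$ are essentially self-adjoint by completeness. So they form a
continuous Fredholm family with domain $H^1$. At $r=0$ the graded index is
$\ind(M;E_+)-\ind(M;E_-)$. At $r=1$ it is the trace of $\omega\otimes\epsilon$ on
harmonic forms, which is the signature of the middle $L^2$-cohomology. The sign
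agrees with our convention, as the case $D=\varnothing$ and (\ref{equ.am}) show.

It remains to identify the $L^2$-cohomology. The forms $v$ with $v$ and $dv$ square
integrable, locally on $M$, constitute a complex of fine sheaves. On $M^\circ$ it
resolves $V$. Near a point of $D_i$, lift the rotations $r_\vartheta$ of $z_i$ to $V$
by flat parallel transport. For $0\le\vartheta\le2\pi$ they are uniformly bounded on
$L^2$, since $\Phi(\partial_\vartheta)$ is bounded. By Cartan's formula, the bounded
operator $\int_0^{2\pi}\iota_{\partial_\vartheta}r_\vartheta^*\,d\vartheta$ is a null
homotopy of $r_{2\pi}^*-1=T^{\pm1}-1$. The inverse of the latter is a fixed
polynomial in $T^{\pm1}$, so it is bounded. Hence the stalk is acyclic, and the
complex resolves $j_!V$. The inclusion of the compactly supported forms therefore
induces an isomorphism onto $L^2$-cohomology. It preserves the intersection form.
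\end{proof}

\subsection{Restriction to Slices}

\begin{lemma}\label{lem.slice}
Let $\gamma$ be admissible and $E=E_\pm$. Let $g:M\to S^{2k}$ be smooth, and let $F$
be its fiber over a point that is a regular value on $M$ and on all intersections
of the $D_i$. If $\beta\in K^0(S^{2k})$ has $\ch\beta=u$, then
\[ \ind(M;E\otimes g^*\beta)=2^k\ind(F;E). \]
\end{lemma}
\begin{proof}
Take a small ball $B$ around the regular value. Lift its coordinate vector fields
to vector fields $v$ with $v(z_i)\in z_iC^\infty$. This is possible locally, and the
condition is convex. The flows identify $g^{-1}(B)$ with $F\times B$, compatibly
with the divisors. Choose a cusp metric that is a product there. Identify $E$ on
$F\times B$ with the pullback of $E|_F$, by parallel transport along the rays of
$B$. Since the curvature is bounded, the two connections differ by a bounded form.

Write $\beta=\beta_1-\beta_0$, with $\beta_0$ trivial and $\beta_1$ identified with
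$\beta_0$ outside a smaller ball. Regard $F\times B$ also as a subset of
$M'=F\times S^{2k}$. Choose smooth functions on $S^{2k}$ with $\chi_0^2+\chi_1^2=1$,
where $\chi_1$ is supported in $B$ and equals $1$ near the smaller ball. The map
\[ (a,b)\longmapsto(\chi_0a-\chi_1b,\ \chi_1a+\chi_0b) \]
is unitary and preserves $H^1$. Up to a bounded operator, it intertwines
$\eth_{M,\beta_1}\oplus\eth_{M',\beta_0}$ with
$\eth_{M,\beta_0}\oplus\eth_{M',\beta_1}$. (This is the relative index argument of
\cite{bunke}.) Hence $\ind(M;E\otimes g^*\beta)=\ind(M';E\otimes\beta)$. The index is
multiplicative on the product $M'$, and the signature operator of $S^{2k}$ twisted
by $\beta$ has index $2^k$.
\end{proof}

\begin{prop}\label{prop.pairing}
Let $(V,h)$ be nonresonant on $(X,D)$, with an admissible metric. For every
$\eta\in K^0(X)$,
\[ \langle\ch_{(2)}\eta,L_*(IC_X(V,h))\rangle
   =\ind(X;E_+\otimes\eta)-\ind(X;E_-\otimes\eta). \]
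\end{prop}
\begin{proof}
Both sides are additive. We may thus assume that $\xi=\ch\eta$ is homogeneous of
degree $2k$ and has a dual slice $F\subset M=X\times S^{2N}$, defined by a map $g$.
Then $g^*\beta=\eta\boxtimes\beta$ modulo torsion. By Lemma \ref{lem.slice} and
multiplicativity,
\[ 2^N\ind(X;E_\pm\otimes\eta)=\ind(M;E_\pm\otimes g^*\beta)=2^{k+N}\ind(F;E_\pm). \]
Now apply Proposition \ref{prop.signindex} to $F$ and use (\ref{equ.defl}).
\end{proof}

\section{Twisted $L$-Classes and Higgs Bundles}
\label{sec.higgs}

Let $(V,h)$ be nonresonant on $(X,D)$. Give $X-D$ the standard K\"ahler metric of
Poincar\'e type, which is a cusp metric. We use the following results of Simpson
\cite{simpson90}, Jost and Zuo \cite{jz}, and Mochizuki
\cite[Chapter 8 and Part 5]{moc07}.
\begin{enumerate}
\item[(H1)] A simple local system on $X-D$ has a tame, purely imaginary,
pluriharmonic metric $\gamma$, unique up to a scalar. For this metric, $\nabla$ is
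the Chern connection of a holomorphic bundle $E$, and $\Phi=\theta+\theta^*$ for a
holomorphic Higgs field $\theta$.
\item[(H2)] The curvature of $\nabla$ is bounded. So are the coefficients of
$\theta$ in a local frame of $\Omega^1_X(\log D)$.
\item[(H3)] For real $a$, the holomorphic sections of norm
$O(\prod|z_i|^{-a-\varepsilon})$ for all $\varepsilon>0$ form a vector bundle
${}_aE$ on $X$. This filtration jumps only at those $a$ for which
$e^{\pm2\pi ia}$ is the phase of an eigenvalue of a local monodromy.
\end{enumerate}

The form $h$ identifies $V$ with its conjugate dual. The dual metric corresponds to
$\gamma(\epsilon^2\,\cdot,\cdot)$, and it again has the properties in (H1). By
uniqueness, exactly one scaling of $\gamma$ has $\epsilon^2=1$. Then
$E=E_+\oplus E_-$ holomorphically, and $\theta$ exchanges the summands. Put
$\bar E_\pm={}_0E_\pm$. By nonresonance, $0$ is not a jump in (H3). So there is a
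$c>0$ such that local sections of $\bar E_\pm$ have norm $O(\prod|z_i|^c)$.

The metric $\gamma$ is admissible. In view of (H2), we need only bound the
derivatives of the coefficients of $\theta$. These coefficients are bounded
holomorphic sections of a bundle with bounded curvature. The local universal covers
have bounded geometry, and on balls of a fixed radius the connection form is bounded
in a radial gauge. Interior elliptic estimates for $\bar\partial$, applied to a
coefficient and then to its derivative, give the bound.

\begin{prop}\label{prop.dolbeault}
Let $\bar G=\bigoplus_p\Omega^p_X(\log D)\otimes\bar E_\pm$. For every
$\eta\in K^0(X)$,
\[ \ind(X;E_\pm\otimes\eta)=\langle\ch\eta,\tau_*[\bar G]\rangle. \]
\end{prop}
\begin{proof}
Let $G$ be the restriction of $\bar G$ to $X-D$, with the metric induced by $\gamma$
and the cusp metric. On a K\"ahler manifold, the signature operator twisted by
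$E_\pm$ is isomorphic to $\sqrt2(\bar\partial+\bar\partial^*)$ on $(0,q)$-forms with
values in $G$, graded by the parity of $q$. It has compact resolvent and bounded
commutators with smooth functions on $X$. So it defines a class in the $K$-homology
of $X$ \cite{bj}. Let $\zeta\in H_{2*}(X;\Q)$ be the Chern character of this class.
Twisted indices are pairings with $\zeta$, and we must show that
$\zeta=\tau_*[\bar G]$.

Define the $\rho_i\ge1$ globally, using Hermitian metrics on $\Oo(D_i)$. Multiply
the metric of $G$ by $\prod\rho_i^N$. As $d\log\rho_i$ is bounded, this changes the
operator, after a unitary conjugation, by a bounded one. So $\zeta$ is unchanged.

We claim that for large $N$, the fine $L^2$ Dolbeault complex of sheaves on $X$
resolves $\bar G$. On a coordinate polydisc with coordinates $x$, the Levi form of
$\varphi=-\sum\log\rho_i+C|x|^2$ dominates a positive multiple of the cusp metric.
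The bundle $G\otimes K_X^{-1}$ has bounded curvature for its original metric. With
the weight $e^{-N\varphi}$ it becomes uniformly Nakano positive, and this weight is
comparable to $\prod\rho_i^N$. The $L^2$ existence theorem
\cite[Theorem VIII.6.1]{demailly} now gives exactness in positive degrees. Sections
of $\bar G$ are square integrable, because they decay like a power of $\prod|z_i|$.
Conversely, let $v$ be a square integrable holomorphic section. Then
$|v|^2e^{C\varphi}$ is plurisubharmonic for large $C$. The mean value inequality on
polydiscs of radii $|z_i|/2$ bounds $|v|$ by a power of $\prod\rho_i$. So $v$ is a
section of $\bar G$, and the claim follows.

To detect $\zeta$ by holomorphic twists alone, we use a family of them. Let
$\mathcal{E}^\bullet$ be a finite locally free resolution of the structure sheaf
$\Oo_\Delta$ of the diagonal in $X\times X$. For $x\in X$, twist the operator by the
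graded bundle $\mathcal{E}^\bullet|_{X\times x}$. The index of this family lies in
$K^0(X)$, and its Chern character is the slant product $\ch(\Oo_\Delta)/\zeta$.

Adding the differential of $\mathcal{E}^\bullet$ and its adjoint is a bounded
perturbation. By the claim, the kernel of the perturbed operator at $x$ is
\[ \mathbb{H}^*(X;\bar G\otimes\mathcal{E}^\bullet|_{X\times x})=\bar G|_x, \]
in degree zero. The kernels have constant dimension, so they form a bundle that
represents the index. This bundle is $\bar G$. Indeed, the harmonic spaces of the
corresponding smooth Dolbeault complexes on the compact manifold $X$ form the bundle
$\bar G$. Including them in $L^2$ and projecting onto our kernels is continuous in
$x$, and it is bijective by the claim.

Thus $\ch(\Oo_\Delta)/\zeta=\ch\bar G$. Since
$\ch(\Oo_\Delta)=\Delta_*(\td(X)^{-1})$, this says that
$\zeta=\ch(\bar G)\td(X)\cap[X]$.
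\end{proof}

\begin{thm}\label{thm.higgs}
If $(V,h)$ is nonresonant on $(X,D)$, then
\begin{align*}
 L_*(IC_X(V,h))
 &=\td_{(2)}\Big(([\bar E_+]-[\bar E_-])\sum_p[\Omega^p_X(\log D)]\Big)\\
 &=\ch_{(2)}(\bar E_+-\bar E_-)\,L^*(X)\prod_i\big(1+\tanh[D_i]\big)\cap[X].
\end{align*}
\end{thm}
\begin{proof}
The first equality follows from Propositions \ref{prop.pairing} and
\ref{prop.dolbeault}, since Chern characters span the even rational cohomology. For
the second, we have $\td_{(2)}\sum_p[\Omega^p_X]=L^*(X)\cap[X]$ and
$[\Omega^1_X(\log D)]=[\Omega^1_X]+\sum_i(1-[\Oo(-D_i)])$. So each $D_i$ contributes
the factor $2/(1+e^{-2[D_i]})=1+\tanh[D_i]$.
\end{proof}

\begin{example}
Let $V$ be unitary of rank one on $\pr^1-\{0,1,\infty\}$, with exponents
$a_1,a_2,a_3\in(0,1)$. Then $\bar E_-=0$ and $\deg\bar E_+=-\sum a_i\in\{-1,-2\}$.
The formula gives the signature $3-2\sum a_i=\pm1$ on the one-dimensional space
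$H^1$.
\end{example}

\begin{thm}\label{thm.alg}
For every self-dual complex $\Fa$ on a compact variety $X$, the class $L_*(\Fa)$ is a
rational linear combination of classes of algebraic subvarieties.
\end{thm}
\begin{proof}
Let $A(X)$ be the quotient of $H_{2*}(X;\Q)$ by the algebraic classes, and let
$\delta:W\to A$ be induced by $L_*$. By Proposition \ref{prop.jump} and Theorem
\ref{thm.higgs}, Proposition \ref{prop.reduce} applies to $\delta$.
\end{proof}

\begin{cor}\label{cor.maps}
Let $Y$ be a closed oriented smooth manifold of dimension $2r$. Let $f:Y\to X$ be a
stratified map, in the sense of Thom, for a Whitney stratification of $Y$ and an
algebraic Whitney stratification of $X$. Then $f_*L_*(Y)$ is algebraic.
\end{cor}
\begin{proof}
The complex $Rf_*\C_Y[r]$ is self-dual. It is algebraically constructible by Thom's
isotopy lemma. The preimage of a slice is a slice, so the $L$-class of this complex
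is $f_*L_*(Y)$.
\end{proof}

\section{The Coherent Signature Class}
\label{sec.sig}

\subsection{Twistor Modules}
Let $P$ be smooth and projective, and let $\lambda$ be the coordinate on the second
factor of $P\times\C$. Let $\Ra$ be the sheaf of rings generated by holomorphic
functions and by the operators $\lambda v$, for vector fields $v$ on $P$. We use
right modules.

By a \emph{twistor module} we mean a regular, purely imaginary, polarized pure
twistor $\mathcal{D}$-module of weight zero, with polarization normalized to be the
identity \cite{sabbah,moc07}. It is a pair $(\Ma,C)$. Here $\Ma$ is a coherent
$\Ra$-module that is \emph{strict}, that is, without $\Oo_\C$-torsion. The Hermitian
pairing $C$ pairs the fibers $\Ma_\lambda$ and $\Ma_{-\lambda}$ for $|\lambda|=1$,
and takes values in currents of top degree. Put $\mu(\lambda)=-\lambda$. We use the
following facts.

\begin{enumerate}
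\item[(T1)] (\cite[Chapter 19]{moc07}.) Twistor modules are orthogonal sums of simple
ones. The functor $\Ma\mapsto\DR(\Ma_1)$ matches simple twistor modules with simple
perverse sheaves. The module of $IC_Z(V)$ is the unique extension of the harmonic
bundle of $V$ with strict support $Z$, and isomorphisms of harmonic bundles extend
uniquely. Pullback by $\mu$ replaces $\theta$ by $-\theta$.

\item[(T2)] (\cite[Theorem 6.1.1]{sabbah}, \cite{moc07}.) Let $f$ be a morphism of
smooth projective varieties. The modules $\Ha^i=\Ha^if_\dagger\Ma$ are strict. They
satisfy the hard Lefschetz theorem for $\Lf=\lambda^{-1}c_1$, where $c_1$ is an ample
class. The Lefschetz decomposition $\Ha^0=\bigoplus_k\Lf^k\Pa^{-2k}$ is orthogonal
for the direct image $C^0$ of $C$. Each $(\Lf^k\Pa^{-2k},(-1)^kC^0)$ is a twistor
module.

\item[(T3)] (\cite[Chapters 3 and 4]{sabbah}, \cite[Chapter 14]{moc07}.) Let $t$ be a
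coordinate, and assume that no summand of $\Ma$ is supported in $t=0$. Near
$\lambda=0$ there is a canonical increasing filtration $\Vf_a$ of $\Ma$, with
discrete real jumps and strict graded pieces. The map $t:\Vf_a\to\Vf_{a-1}$ is
bijective for $a<0$, and $\lambda\partial_t:\gr_a\to\gr_{a+1}$ is bijective for
$a>-1$. The map $\lambda\partial_t:\gr_{-1}\to\gr_0$ is surjective, and
$t:\gr_0\to\gr_{-1}$ is injective. Their composite $N$ is nilpotent on a summand
$\psi$ of $\gr_{-1}$ and invertible on a complement.

The module $\psi$ is defined for all $\lambda$, and its fiber at $\lambda=1$ is the
module of unipotent nearby cycles of $\Ma_1$. Its primitive parts $\Pa_\ell$ for $N$
are twistor modules. Their pairings are universal multiples of
$\Res_{s=0}|t|^{2s-2}C(\lambda^{-\ell}N^\ell\,\cdot,\cdot)$. The other eigenvalues
of the monodromy are described by twistor modules in the same way.

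\item[(T4)] (\cite{kashiwara}, \cite[Chapter 12]{moc15}.) A Hermitian pairing with
values in currents on a regular holonomic $\mathcal{D}$-module induces a Hermitian
pairing on its de Rham complex. Normalized by a constant depending only on
$\dim P$, this construction commutes with projective direct images.
\end{enumerate}

\subsection{Construction and Naturality}

An \emph{involution} of a twistor module is an isomorphism
$\iota:\mu^*(\Ma,C)\to(\Ma,C)$ with square one. We attach two invariants to it.

At $\lambda=1$, the pairing $S=C(\cdot,\iota\,\cdot)$ on $\Ma_1$ is Hermitian. It is
nondegenerate, because $\Ma_1$ is semisimple and $S$ is generically nondegenerate on
each strict support component. By (T4) it defines a class $w(\Ma,\iota)\in W(P)$.

At $\lambda=0$, the de Rham complex $\DR(\Ma_0)$ is the Koszul complex of a coherent
module over $\operatorname{Sym}T_P$. It is $\Oo_P$-linear with coherent cohomology,
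and $\iota$ acts on it. For any bounded complex with these properties, let $\kappa$ be
the alternating sum of the classes of the invariant parts of its cohomology sheaves,
minus the same sum for the anti-invariant parts. This defines $\kappa(\Ma,\iota)$.

If $\Ma$ is supported on $X\subset P$, then $w(\Ma,\iota)\in W(X)$ and, by GAGA,
$\kappa(\Ma,\iota)\in G_0(X)$.

\begin{lemma}\label{lem.defsig}
There is a unique homomorphism $\Sig:W(X)\to G_0(X)$ with
$\Sig w(\Ma,\iota)=\kappa(\Ma,\iota)$ for all $(\Ma,\iota)$ supported on $X$.
\end{lemma}
\begin{proof}
The conjugate dual of the flat connection $\nabla+\Phi$ is $\nabla-\Phi$. So by (T1),
a simple module $\Ma$ is isomorphic to $\mu^*\Ma$ exactly when its perverse sheaf is
self-dual. In that case it has exactly two involutions, which extend $\pm\epsilon$.
Their classes $w$ are the two generators of the corresponding summand of $W(X)$, and
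their classes $\kappa$ are opposite. This defines $\Sig$.

A general $\Ma$ is a sum of isotypic components $\Ma'\otimes H$, with $H$ a finite
dimensional Hilbert space. Two components that are exchanged by $\iota$ contribute
zero to both $w$ and $\kappa$. On a stable component we have
$\iota=\iota'\otimes e$, for a unitary involution $e$ of $H$. Both invariants are then
those of $(\Ma',\iota')$ multiplied by the trace of $e$.
\end{proof}

\begin{prop}\label{prop.natural}
The homomorphism $\Sig$ does not depend on the embedding of $X$, and it is natural for
morphisms of projective varieties. For every $\Fa$,
\begin{equation}\label{equ.degzero}
 \sign R\Gamma(X;\Fa)=\chi(X;\Sig\Fa).
\end{equation}
\end{prop}
\begin{proof}
Let $f$ be as in (T2). The involution $\iota$ acts on the $\Ha^i$, preserves $C^0$,
and anticommutes with $\Lf$. The de Rham functor commutes with direct images, and it
does so $\Oo$-linearly modulo $\lambda$. Strictness and the Lefschetz decomposition
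give
\begin{align*}
 f_*\kappa(\Ma,\iota)=\sum_i(-1)^i\kappa(\Ha^i,\iota)
 &=\sum_{\ell\ge0}(-1)^\ell\sum_{k=0}^\ell(-1)^k\kappa(\Pa^{-\ell},\iota)\\
 &=\sum_{k\ge0}\kappa(\Pa^{-2k},\iota).
\end{align*}
Let $e$ act by $(-1)^k$ on $\Lf^k\Pa^{-2k}$. Then $(\Ha^0,C^0(\cdot,e\,\cdot))$ is a
twistor module with involution $e\iota$, and the last sum is $\kappa(\Ha^0,e\iota)$.
The associated pairing at $\lambda=1$ is $C^0(\cdot,\iota\,\cdot)$, the direct image
of $S$. A Witt class is that of the zeroth perverse cohomology, so (T4) gives
$w(\Ha^0,e\iota)=f_*w(\Ma,\iota)$. Hence $f_*\Sig=\Sig f_*$, with supports.

Two embeddings of $X$ are compared by the diagonal embedding and the two
projections. A morphism of projective varieties is treated in the same way, by its
graph. On a point, both $w$ and $\kappa$ are the trace of $\iota$. This proves
(\ref{equ.degzero}).
\end{proof}

By Lemma \ref{lem.proj}, $\Sig$ extends to all compact varieties. In the next two
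proofs we meet signs that depend only on dimensions and indices. We determine them by
applying (\ref{equ.degzero}) to examples.

\subsection{Nonresonant Local Systems}

\begin{prop}\label{prop.signonres}
If $(V,h)$ is nonresonant on $(X,D)$, then
\[ \Sig IC_X(V,h)=([\bar E_+]-[\bar E_-])\sum_p[\Omega^p_X(\log D)]. \]
\end{prop}
\begin{proof}
Take $P=X$, and let $\iota$ be induced by $\epsilon$. Since no integer is a jump in
(H3), the bundle $\bar E=\bar E_+\oplus\bar E_-$ extends near $\lambda=0$ to a vector
bundle $\mathcal{Q}$ with a logarithmic $\lambda$-connection \cite{moc07}. Let
$\Ra_{\log}\subset\Ra$ be the subring of logarithmic operators. By
\cite[Section 5.3]{moc15}, the two extensions $\Ma[!D]$ and $\Ma[*D]$ are induced from
logarithmic lattices, and these lattices differ only at integer jumps. So near
$\lambda=0$ both extensions, and hence $\Ma$, equal
$(K_X(D)\otimes\mathcal{Q})\otimes_{\Ra_{\log}}\Ra$.

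This tensor product equals the derived one, because the symbols of a local basis of
logarithmic vector fields form a regular sequence. Consequently $\DR(\Ma)$ is
quasi-isomorphic to the logarithmic de Rham complex of $\mathcal{Q}$. Its terms are
$\lambda^{-p}\Omega^p_X(\log D)\otimes\mathcal{Q}$. Modulo $\lambda$, the involution
acts on the $p$th term by $(-1)^p\epsilon$, up to a common sign. The factor $(-1)^p$
cancels the sign from the cohomological degree.

On $X-D$, the pairing $S$ is a universal multiple of
$\gamma(\cdot,\epsilon\,\cdot)=h$. So the formula holds up to a sign that depends only
on $\dim X$. Take an example with $D=\varnothing$ and nonzero signature. Then
(\ref{equ.am}) and (\ref{equ.degzero}) show that the sign is positive.
\end{proof}

\subsection{Kummer Twists}

\begin{prop}\label{prop.sigjump}
The transformation $\Sig$ satisfies the jump formula.
\end{prop}
\begin{proof}
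Let $[\Fa]=w(\Ma,\iota)$ on $P\times\pr^1$, with $\Ma$ simple. For $c\in\{0,\infty\}$,
let $\Pa_{c,\ell}$ be the primitive parts of (T3) along $t=c$. The involution
preserves the $\Vf$-filtration and commutes with $\lambda^{-1}N$. So it induces an
involution of each $\Pa_{c,\ell}$.

\emph{The jump at $\lambda=1$.} Beilinson's construction can be carried out on
$\Ma_1$, with the pairing $|t|^{2s}S$ and modulo a high power of $s$. A pairing
between $j_!$ and $j_*$ is determined by its restriction to $P\times\C^*$, for
$\mathcal{D}$-modules as well as for sheaves. So the de Rham functor carries this
construction to that of Section \ref{sec.kummer}, with its form. On the
$\mathcal{D}$-module side it yields the unipotent nearby cycles of the
$\Vf$-filtration with the residue pairing, and $s$ acts as $\pm N$
\cite[Section 4.3]{moc15}. Comparison with (T3) gives
\begin{equation}\label{equ.a}
 J(\Fa)=\sum_{c,\ell}a_{c,\ell}\,w(\Pa_{c,\ell},\iota),
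\end{equation}
with signs $a_{c,\ell}$ that depend only on $c$, $\ell$ and $\dim P$.

\emph{The jump at $\lambda=0$.} Let $(\Ma^s,\iota)$ be the module of $\Fa^s$. Its
localization along $t=0,\infty$ is that of $\Ma$ tensored with $t^s$
\cite[Section 11.3]{moc15}. The two localizations thus have the same underlying
$\Oo$-module and the same involution. Their operators $\lambda\partial_t$ differ by
$\pm\lambda s/t$, which vanishes modulo $\lambda$. Their $\Vf$-filtrations differ by a
shift of $\pm s$.

By (T3), we may compute a de Rham complex near $t=c$ by replacing
$[\Ma\to\Ma]$, in the $t$-direction, with the subcomplex $[\Vf_{-1}\to\Vf_0]$. This
remains valid modulo $\lambda$, by strictness. For small $s>0$, the filtration of
$\Ma^s$ has no integer jumps. Its subcomplex, written in terms of the filtration of
$\Ma$ and a local coordinate $t$ at $c$, is therefore
\[ [\Vf_{-1}\to t^{-1}\Vf_{-1}]\qquad\text{or}\qquad[\Vf_{<-1}\to\Vf_{<0}], \]
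according to the direction of the shift.

Modulo $\lambda$, all these complexes have the same differential. The first contains
$[\Vf_{-1}\to\Vf_0]$, with quotient $\psi/N\psi$. The second is contained in
$[\Vf_{-1}\to\Vf_0]$, and the quotient $[\gr_{-1}\to\gr_0]$ is quasi-isomorphic to
$\ker N$. The monodromy filtration induces filtrations on $\psi/N\psi$ and on
$\ker N$. Their graded pieces are the strict modules $\Pa_{c,\ell}$ and
$N^\ell\Pa_{c,\ell}$, respectively. By the additivity of $\kappa$,
\begin{equation}\label{equ.b}
 \kappa(\Ma^s,\iota)-\kappa(\Ma,\iota)
 =\sum_{c,\ell}b_{c,\ell}\,\kappa(\Pa_{c,\ell},\iota),
\end{equation}
with signs $b_{c,\ell}$ that again depend only on $c$, $\ell$ and $\dim P$.

\emph{Comparison of the signs.} Fix $c$ and $\ell$. The Legendre family gives a rank
two local system on $\pr^1-\{0,1,\infty\}$, which we arrange to have unipotent
monodromy at $c$. Take its $\ell$th symmetric power. Twist it by a general unitary
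character that is ramified only at the other two points. The result is simple and
self-dual. Its monodromy is a single unipotent Jordan block of size $\ell+1$ at $c$,
and has no eigenvalue $1$ at the other point of $\{0,\infty\}$.

Place this local system on $\{p\}\times\pr^1$, for a point $p\in P$. Then
$\Pa_{c,\ell}$ is the only nonzero primitive part, and its signature is $\pm1$. By
Proposition \ref{prop.jump} and (\ref{equ.degzero}), the signature of (\ref{equ.a})
equals the Euler characteristic of (\ref{equ.b}). Hence $a_{c,\ell}=b_{c,\ell}$.
Equations (\ref{equ.a}) and (\ref{equ.b}) now give the jump formula.
\end{proof}

\section{The Riemann-Roch Theorem and Gysin Restriction}
\label{sec.rr}

\begin{thm}\label{thm.rr}
On compact complex algebraic varieties, the natural transformation
$\Sig:W\to G_0$ satisfies
\[ L_*=\td_{(2)}\circ\Sig. \]
It is the only natural transformation that satisfies the jump formula and takes the
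values of Proposition \ref{prop.signonres}. It becomes surjective after inverting $2$.
\end{thm}
\begin{proof}
The difference $L_*-\td_{(2)}\circ\Sig$ is natural. It satisfies the jump formula by
Propositions \ref{prop.jump} and \ref{prop.sigjump}. It vanishes on nonresonant local
systems by Theorem \ref{thm.higgs} and Proposition \ref{prop.signonres}. So it is zero
by Proposition \ref{prop.reduce}. The same proposition gives uniqueness.

Let $\pi:Z'\to Z$ resolve an irreducible subvariety $Z\subset X$. Then
$\Sig(\pi_*IC_{Z'})=\pi_*\sum_p[\Omega^p_{Z'}]$, which equals $2^{\dim Z}[\Oo_Z]$ modulo
sheaves of smaller dimension. Surjectivity follows by induction.
\end{proof}

The transformation $\tau_*$ takes values in Chow groups \cite{fulton}. We obtain the
natural lift
\[ L^A_*=\td_{(2)}\circ\Sig:W(X)\longrightarrow A_*(X)\otimes\Q \]
of the Cappell-Shaneson transformation.

\begin{example}
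Let $V$ be a unitary local system of rank one on a smooth curve $X$, with associated
line bundle $E\in\operatorname{Pic}^0(X)$. Then $\Sig IC_X(V)=[E]+[E\otimes K_X]$, so
$L^A_*(IC_X(V))=[X]+2c_1(E)$. The homology class does not depend on $V$, but the Chow
class determines $V$ up to a character of finite order.
\end{example}

\begin{example}\label{ex.hodge}
Let $X$ be projective and irreducible of dimension $n$. The twistor module of $IC_X$
is the Rees module of the Hodge module $IC^H_X$ \cite[Section 13.5]{moc15}. The
involution acts on $\gr^F_p\DR$ by $(-1)^p$, up to a common sign. Hence $\Sig IC_X$ is
the motivic Chern class $MHC_y[IC^H_X[-n]]$ of \cite{bsy} at $y=1$. The common sign is
fixed by the generic rank, which is $2^n$ on both sides. In this case Theorem
\ref{thm.rr} reads $L_*(X)=IT_{1*}(X)$.
\end{example}

We conclude with the form that the Gysin formula of \cite{banagl} takes for arbitrary
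coefficients and modulo rational equivalence. For Hodge modules, restrictions of this
kind are treated in \cite{fps2}.

\begin{thm}
Let $g:H\hookrightarrow P$ be an embedding of smooth projective varieties, with normal
bundle $\nu$. Let $IC_Z(V,h)$ be a simple self-dual perverse sheaf on $P$. Assume that
$H$ is transverse to an adapted Whitney stratification of $Z$, and put $Y=Z\cap H$. Then
\[ g^!L^A_*(IC_Z(V,h))=L^*(\nu)\cap L^A_*(IC_Y(V,h))\quad\text{in }A_*(Y)\otimes\Q . \]
\end{thm}
\begin{proof}
Let $(\Ma,\iota)$ be the module of $IC_Z(V,h)$. Locally, $H$ is obtained by cutting
successively with transverse hypersurfaces $t=0$. At each step the vanishing cycles
are zero for all eigenvalues. By (T3), the $\Vf$-filtration is then $t$-adic, $t$ acts
injectively, and $\Ma/\Ma t=\psi$ is a twistor module. So the restriction $\Ma_H$ of
$\Ma$ is strict and agrees with the derived restriction. The local pairings glue,
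because they are determined generically. Thus $\Ma_H$ is the twistor module that
extends the restricted harmonic bundle, and $w(\Ma_H,\iota)=\pm[IC_Y(V,h)]$.

Filter the restriction of $\DR(\Ma_0)$ to $H$ by the number of conormal factors. Each
such factor shifts the degree by one and changes the sign of $\iota$. Hence
\[ g^!\Sig IC_Z(V,h)=\pm\sum_p[\Lambda^p\nu^*]\cdot\Sig IC_Y(V,h) \]
in $G_0(Y)$. The sign depends only on the dimensions of $P$, $H$ and $Z$. It is
positive, as one sees from linear subspaces with constant coefficients. Finally, apply
$\td_{(2)}$ and use $g^!\tau_*=\td(\nu)\cap\tau_*g^!$ \cite[Chapter 18]{fulton}. Each
Chern root $x$ of $\nu$ contributes the factor $x/\tanh x$.
\end{proof}

\end{document}
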